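\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\1}{\mathbf 1}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\eqd}{\stackrel{\mathrm d}{=}}

\title[Critical beta-splitting from selection]{Critical beta-splitting is universal under selection on a heritable trait}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Aldous's beta-splitting rule fits real phylogenies at its critical value $\beta=-1$, and he observed that no simple model of evolution predicts this. We show that selection does. Let species branch at a constant rate and carry a Brownian trait, keep a growing but subexponential number of the fittest, and sample from them. In the resulting tree, the empirical law of the split of a clade of size $m$ approaches the critical beta-splitting law in total variation as $m\to\infty$, and leaves have depth of order $\log^2n$. No parameter is tuned, and the same holds for a general class of branching random walks. For one step law the splitting probabilities and clade frequencies agree exactly with those of the critical beta-splitting tree, for every $m$. The underlying fact is that $\beta=-1$ is the critical point of multiplicative cascades. With ongoing extinction and net growth rate $r<1/3$, the exponent is $\beta=-1+r/(1-r)$.
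\end{abstract}

\maketitle

\section{Introduction}

The beta-splitting tree of Aldous~\cite{Ald96} divides a clade with $m$ leaves into clades of sizes $i$ and $m-i$ with probability
\[
q^{(\beta)}_m(i)\propto\frac{\Gamma(\beta+i+1)\,\Gamma(\beta+m-i+1)}{i!\,(m-i)!}.
\]
Neutral speciation and extinction give $\beta=0$, the Yule tree. Published phylogenies instead lie near the critical value $\beta=-1$~\cite{Ald01,BF}, where the rule is $q^*_m(i)=m/(2h_{m-1}i(m-i))$ with $h_k=\sum_{j\le k}1/j$. The critical tree DTCS$(n)$ is by now understood in detail. We refer to the survey~\cite{AJ2}, to Brandenberger, Chin and Mossel~\cite{BCM} and Svihla~\cite{Svi} for its clade counts, and to~\cite{AP,CMS,Ma} for heights. Why it should describe evolution is not understood. Aldous~\cite{Ald01} posed this as a puzzle: neither the Yule process ``nor any other simple stochastic model predicts the observed pattern of imbalance''. We prove that selection on a heritable trait predicts it.

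We use two standard models, each started from one species.
\begin{itemize}
\item In the \emph{Brownian model}, each species splits in two at rate $1$. Its trait moves as a standard Brownian motion and is passed to both daughters.
\item In the \emph{discrete model}, each species has two daughters in the next generation, whose traits differ from its own by i.i.d.\ steps. The steps have a continuous density $f$ with $\sup_xe^{cx}f(x)<\infty$ for all $c\ge0$.
\end{itemize}
At time $T$ only the $K_T$ species with the highest traits survive, where
\begin{equation}\label{eq:K}
1\ll\log K_T\ll T\quad\text{(Brownian)},\qquad \log^3T\ll\log K_T\ll\sqrt T\quad\text{(discrete)}.
\end{equation}
The \emph{sampled tree} is the genealogy of $n$ uniformly chosen survivors, with edge lengths and unary vertices erased.

We measure imbalance as one does with data, by pooling all the splits of a tree. Given binary trees with $n$ leaves, let $N_n(i,j)$ be the number of vertices whose left and right subtrees have $i$ and $j$ leaves. The trees have \emph{split frequencies} $\rho$ if $N_n(i,j)/n\to\rho(i,j)$ in probability for all $i,j\in\N=\{1,2,\dots\}$. In that case we put
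\[
a(m)=m\sum_{i+j=m}\rho(i,j),\qquad q_m(i)=\frac{m\,\rho(i,m-i)}{a(m)}.
\]
Thus $a(m)$ is the fraction of leaves lying in a clade of size $m$, and $q_m$ is the observed splitting law of those clades. For DTCS$(n)$ these quantities are~\cite{AJL,Jan,BCM}
\[
q^*_m,\qquad a^*(m)=\frac{6h_{m-1}}{\pi^2(m-1)},\qquad\rho^*(i,j)=\frac{3}{\pi^2\,ij\,(i+j-1)}.
\]
We write $\asymp$ when a ratio is bounded above and below by positive constants depending only on the model.

\begin{thm}\label{thm:main}
For each of the two models there are random trees $\T_n$ and a constant $\sigma>0$, not depending on the sequence $K_T$ in \eqref{eq:K}, such that the following hold.
\begin{enumerate}
\item\label{m:conv} For each $n$, the sampled tree converges in law to $\T_n$ as $T\to\infty$.
\item\label{m:rho} The trees $\T_n$ have split frequencies $\rho\asymp\rho^*$, and $\sigma^2\,ij(i+j)\rho(i,j)\to1$ as $j/i\to\infty$.
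\item\label{m:tv} We have $q_m(i)\asymp q_m^*(i)$ for all $1\le i<m$. As $m\to\infty$,
\[
\sum_{i=1}^{m-1}|q_m(i)-q^*_m(i)|\to0\qquad\text{and}\qquad a(m)\sim\frac{2\log m}{\sigma^2m}.
\]
\item\label{m:depth} The average leaf depth of $\T_n$, divided by $\log^2n$, tends to $\sigma^{-2}$ in probability. The depth of a uniform leaf, divided by $\log^2n$, tends in law to $\sigma^{-2}\tau$, where $\E e^{-s\tau}=1/\cosh\sqrt{2s}$.
\end{enumerate}
In the Brownian model $\sigma=1$.
\end{thm}

For one step law the agreement is exact.

\begin{thm}\label{thm:exact}
In the discrete model, let the steps instead have density $\frac2\pi e^{-x}(e^x-1)^{-1/2}$ on $(0,\infty)$. Then Theorem~\ref{thm:main} holds with $\sigma^2=\pi^2/3$, and $\rho=\rho^*$. That is, $q_m=q^*_m$ and $a(m)=a^*(m)$ for every $m\ge2$.
\end{thm}

The limit in Theorem~\ref{thm:main}\ref{m:tv} for the splitting law depends neither on the step law nor on the strength of selection. It implies that the smaller daughter of a clade of size $m$ has median size $m^{1/2+o(1)}$, and this median is the statistic used in~\cite{Ald01}. In Theorem~\ref{thm:exact} the average depth is asymptotic to $\frac3{\pi^2}\log^2n$, again as in DTCS$(n)$.

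\begin{rem}
The tree $\T_n$ is not DTCS$(n)$, even in Theorem~\ref{thm:exact}. Leaf depths concentrate in DTCS$(n)$~\cite{AP}, and by~\ref{m:depth} they do not in $\T_n$. So the two trees have the same split frequencies, but the spread of leaf depths tells them apart. We also let $T\to\infty$ before $n\to\infty$, and make no claim about the tree of all $K_T$ survivors.
\end{rem}

\subsection{Cascade trees}\label{sub:cascade}
The trees $\T_n$ belong to a larger family. Let $A$ be a positive random variable, put $\Phi(s)=2\E A^s$, and assume that
\begin{equation}\label{eq:A}
\log A\text{ has a density }\alpha,\qquad\Phi<\infty\text{ near }1,\qquad\Phi(1)=1,\qquad\Phi'(1)\le0.
\end{equation}
Call $A$ \emph{critical} if $\Phi'(1)=0$ and \emph{subcritical} otherwise. In the critical case set $\sigma^2=\Phi''(1)$. By Durrett and Liggett~\cite{DL}, the equation
\begin{equation}\label{eq:fix}
D\eqd A(D_1+D_2),
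\end{equation}
with $D_1,D_2$ copies of $D$ and all variables on the right independent, has a positive solution that is unique up to scale.

On the binary tree $\bigcup_k\{1,2\}^k$, take i.i.d.\ copies $A_v$ of $A$ and variables $D_v=A_v(D_{v1}+D_{v2})$, $v\neq\varnothing$, such that the $D_v$ in each generation are i.i.d.\ copies of $D$, independent of the $A_u$ in earlier generations. Put
\[
V_v=-\sum_{\varnothing\prec u\preceq v}\log A_u,\qquad\mu(vi)=e^{-V_v}D_{vi}\quad(i=1,2).
\]
The \emph{cascade measure} $\mu$ gives mass $\mu(v)$ to the infinite rays through $v$. Its total mass is $M=D_1+D_2$. The \emph{cascade tree} is the tree spanned by $n$ independent samples from $\mu/M$. Finally, let
\[
p_i(z)=\E\Big[e^{-zD}\frac{(zD)^i}{i!}\Big],\qquad I(i,j)=\int_0^\infty p_i(z)p_j(z)\frac{dz}{z^2},\qquad I=\sum_{i,j\ge1}I(i,j).
\]
Our main technical theorem is the following.

\begin{thm}\label{thm:cascade}
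Assume \eqref{eq:A}.
\begin{enumerate}
\item\label{c:lln} The cascade trees have split frequencies $\rho(i,j)=I(i,j)/I$.
\item\label{c:exp} In the critical case let $\kappa=1$. In the subcritical case suppose that $\Phi(\kappa)=1$ for some $\kappa\in(1,2)$, and that $\Phi$ is finite on a neighborhood of $[1-\kappa,\kappa]$. If $e^{\kappa u}\alpha(u)$ is continuous and $O(e^{-\delta|u|})$ for some $\delta>0$, then
\[
q_m(i)\asymp q_m^{(\kappa-2)}(i),\qquad1\le i<m.
\]
In the critical case, moreover, $\rho\asymp\rho^*$ and $\sigma^2ij(i+j)\rho(i,j)\to1$ as $j/i\to\infty$.
\item\label{c:exact} Let $\beta\ge-1$ and $1/(4A)\sim\mathrm{Beta}(\beta+\frac52,\beta+\frac32)$. Then \eqref{eq:A} holds and $q_m=q_m^{(\beta)}$ for all $m$. This cascade is critical exactly when $\beta=-1$, and then $\sigma^2=\pi^2/3$ and $\rho=\rho^*$.
\end{enumerate}
\end{thm}

The value $\beta=-1$ was named critical because the order of leaf heights changes there. Theorem~\ref{thm:cascade} identifies it with the freezing point of Derrida and Spohn~\cite{DS}. Selection drives a population to that point, which is why nothing has to be tuned.

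\subsection{Ongoing extinction}
Selection may also act at all times. In the Brownian model, fix $x>0$ and $0<\theta<\sqrt2$, start from trait $0$, and kill a species at time $t$ if its trait falls to $\theta t-x$. This is Kesten's branching Brownian motion with absorption. It survives with positive probability, and the number of species then grows at exponential rate $r=1-\theta^2/2$.

\begin{thm}\label{thm:queen}
Conditionally on survival, the genealogy of $n$ species chosen uniformly among all those alive at time $T$ converges in law as $T\to\infty$. The limit trees have split frequencies that do not depend on $x$. If $r<1/3$, then
\[
q_m(i)\asymp q^{(\beta)}_m(i)\quad\text{for all }1\le i<m,\qquad\text{where }\ \beta=-1+\frac r{1-r}.
\]
\end{thm}

In this model, then, $\beta$ is close to $-1$ whenever extinction nearly balances speciation.

\subsection{Proof ideas}
Take a Poisson sample of intensity $\lambda\mu$. The daughters of a vertex $v$ have expected sample sizes $zD_{v1}$ and $zD_{v2}$, where $z=\lambda e^{-V_v}$. By renewal theory, the values of $z$ in the tree have intensity proportional to $dz/z^2$. At criticality the density $f_D$ of $D$ decays like $y^{-2}$. Pairs of daughter sizes $x\ll y$ therefore have intensity
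\[
\int_0^\infty f_D(x/z)f_D(y/z)\frac{dz}{z^4}\approx\frac{\mathrm{const}}{y^2}\int_0^\infty f_D(x/z)\frac{dz}{z^2}=\frac{\mathrm{const}}{xy^2}.
\]
The law of $D$ has dropped out, and the factor $1/x$ is the critical rule. The exact cases are those in which $1/D$ is a gamma variable.

The obstacle at criticality is that the Poissonized split counts have infinite mean, so the usual route to laws of large numbers such as Nerman's~\cite{Ner} is closed. We get upper bounds by imposing a barrier. They must be sharp, because a tree with $n$ leaves has exactly $n-1$ splits.

Several ingredients are known. The role of the critical measure in the ancestry of extreme particles goes back to~\cite{DS}; see Mallein~\cite{Mal}. For the Brownian model, Theorem~\ref{thm:main}\ref{m:conv} follows directly from a theorem of Flath~\cite{Fla}, who treats samples of size two. Proposition~\ref{prop:level} is a random walk analogue of results in~\cite{Fla,MR}. The barrier and spine methods are those of~\cite{BK,AS}, and a related volume limit for a critical cascade appears in~\cite{ADH}. Inverse gamma total masses occur in other solvable models~\cite{FB,CCM}. What is new here is the shape of the tree and its identification with beta-splitting.

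Earlier explanations of the imbalance use heritable or age-dependent speciation rates~\cite{Hea,HHSS,KS}. They rest on simulations or heuristics and on a fitted parameter. Extinction that depends on a non-heritable trait gives $\beta=0$~\cite{LS}. Work on genealogies under selection~\cite{BDMM,BBS} looks at a coarser time scale, on which binary splits fuse into multiple mergers. We know of no earlier derivation of the critical rule from selection, or from any untuned model of diversification.

\subsection{Organization}
Theorem~\ref{thm:cascade} is proved in section~\ref{sec:tech}. Section~\ref{sec:sel} shows that selection produces the critical cascade and section~\ref{sec:depth} treats depths; together they give Theorems~\ref{thm:main} and~\ref{thm:exact}. Theorem~\ref{thm:queen} is proved in section~\ref{sec:queen}. One moment estimate is postponed to appendix~\ref{app}.

\section{Proof of the main technical theorem}\label{sec:tech}

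\subsection{Known facts}
Let $\F_k=\sigma(A_v:|v|\le k)$. Under $\P_y$ all positions $V_v$ are shifted by $y$, so $\mu$ is multiplied by $e^{-y}$. Let $S$ be the random walk, started at $y$ under $\P_y$, whose steps satisfy $\E_0F(S_1)=2\E[AF(-\log A)]$. Its drift is $-\Phi'(1)$, and in the critical case its step variance is $\sigma^2$. Write $\underline S_k=\min_{l\le k}S_l$, and let $v_l$ be the ancestor of $v$ in generation $l$. The many-to-one formula reads
\begin{equation}\label{eq:m21}
\E_y\sum_{|v|=k}F(V_{v_0},\dots,V_{v_k})=e^{-y}\,\E_y\big[e^{S_k}F(S_0,\dots,S_k)\big].
\end{equation}

The sum $W_k=\sum_{|v|=k}e^{-V_v}$ is a martingale. In the subcritical case it converges in $L^p$ for some $p\in(1,2)$ with $\Phi(p)<1$~\cite{KP}, and we fix the scale of $D$ by taking $M=\lim W_k$. In the critical case $W_k\to0$ almost surely, so $\min_{|v|=k}V_v\to\infty$, and we may take~\cite{BK,Shi}
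\begin{equation}\label{eq:deriv}
\mu(v)=\lim_{k\to\infty}\sum_{u\succeq v,\ |u|=k}V_ue^{-V_u}.
\end{equation}
For some $c_D\in(0,\infty)$,
\begin{equation}\label{eq:tail}
x^\kappa\,\P(D>x)\to c_D\qquad\text{as }x\to\infty.
\end{equation}
This holds with $\kappa=1$ for every critical $A$ by Buraczewski~\cite{Bur}. It holds for subcritical $A$ with $\kappa$ as in Theorem~\ref{thm:cascade}\ref{c:exp} by Liu~\cite{Liu}.

The remaining facts concern the critical case. Let $H^\pm$ be the absolute values of the first ascending and descending ladder heights of $S$, and let $U^\pm$ be their renewal measures. Then $\E H^+\E H^-=\sigma^2/2$~\cite[Chapters XII, XVIII]{Fel}. The function $R(y)=\E H^-\cdot U^-[0,y]$, $y\ge0$, satisfies
\[
R(y)\asymp1+y,\qquad R(y)\sim y\ \ (y\to\infty),\qquad\E_y[R(S_1);S_1\ge0]=R(y).
\]
Let $G_y(dx)=\sum_{k\ge0}\P_y(S_k\in dx,\underline S_k\ge0)$. Cutting the path at its minimum gives
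\[
\int F\,dG_y=\int_{[0,y]}U^-(dw)\int U^+(du)\,F(y-w+u).
\]
Renewal measures are uniformly bounded on unit intervals. This and the key renewal theorem yield
\begin{gather}
G_y[l,l+1]\le C(1+\min(y,l)),\qquad y,l\ge0,\label{eq:G1}\\
\lim_{L\to\infty}\int F(x-L)\,G_y(dx)=\frac{2R(y)}{\sigma^2}\int F(x)\,dx,\label{eq:G2}
\end{gather}
the latter for continuous $F$ with exponential decay at $\pm\infty$. We also use the local estimates
\begin{align}
\P_y(S_t\in[x,x+1],\ \underline S_t\ge0)&\le C(1+x)(1+y)\,t^{-3/2},\label{eq:L1}\\
\P_y(S_t\in[x,x+\Delta),\ \underline S_t\ge0)&\sim c_*\Delta R(y)\,x\,t^{-3/2}.\label{eq:L2}
\end{align}
The first holds for all $x,y\ge0$ and $t\ge1$~\cite[Section 2]{AS}. The second holds, with a constant $c_*>0$, for fixed $y\ge0$ and $\Delta>0$ when $1\ll x\ll\sqrt t$~\cite[Proposition 18]{Don}.

\subsection{The normalizing constant}
Our lower bounds will come from counting all splits, so we need the exact value of $I$. Put $\psi(z)=1-\E e^{-zD}$. For $B\subset\N^2$ let
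\[
P_B(z)=\sum_{(i,j)\in B}p_i(z)p_j(z),\qquad\gamma_B(x)=e^xP_B(e^{-x}),\qquad I(B)=\int\gamma_B=\sum_{(i,j)\in B}I(i,j).
\]
We have $P_{\N^2}=\psi^2$, and $\psi(z)\le Cz^{3/4}$ because $\E D^{3/4}<\infty$. So $\gamma_B$ is continuous and $O(e^{-|x|/2})$, and $I<\infty$. Set $\rho(B)=I(B)/I$.

\begin{lem}\label{lem:I}
In the critical case, $c_D=1/2$ and $I=\sigma^2/2$.
\end{lem}

\begin{proof}
By \eqref{eq:tail}, $\psi(z)\sim c_Dz\log(1/z)$ as $z\to0$. Hence \eqref{eq:deriv} gives
\[
\E[e^{-M}\mid\F_k]=\prod_{|v|=k}\big(1-\psi(e^{-V_v})\big)^2\to e^{-2c_DM}.
\]
The left side tends to $e^{-M}$, so $c_D=1/2$.

Equation \eqref{eq:fix} says that $\psi(z)=2\E\psi(Az)-\E\psi(Az)^2$. For $g(x)=e^x\psi(e^{-x})$ this becomes
\[
\E_0\,g(x+S_1)-g(x)=\tfrac12\E_0\,\gamma_{\N^2}(x+S_1).
\]
Integrate over $x\le L$, using $g(x)\le e^x$, $\E_0e^{S_1}=2$ and $\E_0S_1=0$. This gives
\[
\frac I2=\lim_{L\to\infty}\E_0\int_L^{L+S_1}\big(g(x)-g(L)\big)\,dx.
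\]
With $z=e^{-x}$ we have $g'(x)=\int_0^\infty ze^{-zt}\,t\,\P(D>t)\,dt$. This is bounded and tends to $c_D$ as $x\to\infty$. By dominated convergence the limit above is $c_D\sigma^2/2$.
\end{proof}

\subsection{Law of large numbers}
For independent $Y_v\ge0$ and $\delta>0$, a union bound and Chebyshev's inequality give
\begin{equation}\label{eq:cheb}
\P\Big(\Big|\sum_vY_v-\sum_v\E[Y_v\wedge1]\Big|>\delta\Big)\le(1+\delta^{-2})\sum_v\E[(Y_v\wedge1)^2].
\end{equation}
We use this to reduce the law of large numbers to a first moment computation, in a form that also serves in section~\ref{sec:queen}.

Let $\nu$ be a random measure of finite total mass $M$ on the infinite rays of a random binary tree. Take a Poisson sample of intensity $\lambda\nu$. Let $\cN_\lambda(B)$ count the splits with sizes in $B$ in the tree it spans. Let $\cN^v_\lambda(B)$ be the same count for the sample points descending from $v$. Suppose that for each $k$ a $\sigma$-field $\F_k$ determines a finite set $\cC_k$ of individuals which meets every ray once. Suppose also that the subtrees of the $v\in\cC_k$, with their measures, are independent given $\F_k$.

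\begin{lem}\label{lem:lln}
Let $\rho$ be a probability measure on $\N^2$, and let $M_k\to M$ in probability. Assume the following.
\begin{enumerate}[label=(\alph*)]
\item\label{h:a} $\varepsilon_k:=\sum_{v\in\cC_k}\E[(\nu(v)\wedge1)^2\mid\F_k]\to0$ in probability.
\item\label{h:b} For each $B\subset\N^2$ there are variables $0\le\widetilde\cN^v_\lambda\le\cN^v_\lambda(B)$, $v\in\cC_k$, independent given $\F_k$, with
\[
\lim_{\lambda\to\infty}\lambda^{-1}\sum_{v\in\cC_k}\E[\widetilde\cN^v_\lambda\mid\F_k]=\rho(B)M_k\quad\text{a.s.}
\]
They equal $\cN_\lambda^v(B)$ for all $v$ and $\lambda$ on an event whose probability tends to $1$ as $k\to\infty$.
\end{enumerate}
Then \ref{h:a} alone implies that $\nu$ has no atoms. Under both assumptions, and conditionally on $M>0$, the trees spanned by $n$ samples from $\nu/M$ have split frequencies $\rho$.
\end{lem}

\begin{proof}
For $\delta<1$ we have $\P(\max_{v\in\cC_k}\nu(v)>\delta\mid\F_k)\le\delta^{-2}\varepsilon_k$, so there are no atoms.

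Put $Y_v=\widetilde\cN^v_\lambda/\lambda$. The count $\widetilde\cN^v_\lambda$ is at most the number of sample points descending from $v$, which is Poisson with mean $\lambda\nu(v)$. Hence
\[
\limsup_{\lambda\to\infty}\sum_{v\in\cC_k}\E[(Y_v\wedge1)^2\mid\F_k]\le\varepsilon_k.
\]
Also $\cN_\lambda(B)\le|\cC_k|+\sum_v\cN_\lambda^v(B)$. Apply \eqref{eq:cheb} given $\F_k$, and let $\lambda\to\infty$ and then $k\to\infty$. For every $\delta>0$ we obtain
\[
\P\big(\cN_\lambda(B)/\lambda>\rho(B)M+\delta\big)\to0.
\]
The same holds for $B^c$. If the sample is nonempty, $\cN_\lambda(B)+\cN_\lambda(B^c)$ is its size minus one, so this sum divided by $\lambda$ tends to $M$. Since $\rho(B)+\rho(B^c)=1$, it follows that
\begin{equation}\label{eq:pois}
\cN_\lambda(B)/\lambda\to\rho(B)M\quad\text{in probability}.
\end{equation}

Now realize the Poisson sample as the first $\Pi(\lambda M)$ terms of an i.i.d.\ sequence from $\nu/M$, where $\Pi$ is an independent Poisson process of rate $1$. The clades containing a given leaf have distinct sizes. So adding a leaf destroys at most one split of type $(i,j)$ and creates at most one, and $|N_{n+1}(i,j)-N_n(i,j)|\le1$. Given $\delta>0$, choose a finite set $\Theta$ such that, with probability at least $\P(M>0)-\delta$, some $t\in\Theta$ has $|tM-1|\le\delta$. On this event, \eqref{eq:pois} with $\lambda=tn$, $t\in\Theta$, gives $|N_n(i,j)/n-\rho(i,j)|\le2\delta+o(1)$ in probability.
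\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cascade}\ref{c:lln}]
We apply Lemma~\ref{lem:lln} to $\mu$, with $\cC_k$ the $k$th generation.

Consider first the critical case. The tail \eqref{eq:tail} gives $\E(zM\wedge1)^2\le Cz$, so $\varepsilon_k\le CW_k\to0$. Let $\widetilde\cN_\lambda^v$ count only splits at vertices $u\succeq v$ such that $V\ge0$ on the whole path from $v$ to $u$. Nothing is lost when $V_u\ge0$ for all $|u|\ge k$, and the probability of this tends to $1$. Given the positions on the path to $u$, there is a split at $u$ with sizes in $B$ with probability $P_B(\lambda e^{-V_u})$. If $V_v=y\ge0$, then \eqref{eq:m21}, \eqref{eq:G2} and Lemma~\ref{lem:I} give
\[
\lambda^{-1}\E[\widetilde\cN^v_\lambda\mid\F_k]=e^{-y}\int\gamma_B(x-\log\lambda)\,G_y(dx)\to\rho(B)R(y)e^{-y}.
\]
So \ref{h:b} holds with $M_k=\sum_{|v|=k}R(V_v)e^{-V_v}\1_{V_v\ge0}$, which tends to $M$ by \eqref{eq:deriv}.

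In the subcritical case $\E\varepsilon_k\le\Phi(p)^k\,\E M^p\to0$. By \eqref{eq:m21} and the renewal theorem on the line,
\[
\lambda^{-1}\E_y\cN_\lambda(B)=e^{-y}\sum_{k\ge0}\E_y\gamma_B(S_k-\log\lambda)\to e^{-y}\frac{I(B)}{-\Phi'(1)}.
\]
For $B=\N^2$ the left side tends to $\E_yM=e^{-y}$, because $\mu$ has no atoms. Therefore
\begin{equation}\label{eq:Isub}
I=-\Phi'(1),
\end{equation}
and \ref{h:b} holds without truncation, with $M_k=W_k$.
\end{proof}

\subsection{The splitting exponent}
We first upgrade \eqref{eq:tail} to a density estimate. An exact identity then extracts the beta-splitting weights from $I(i,j)$. Below, $\Gamma_s$ denotes a gamma variable of shape $s$, independent of everything else.

\begin{proof}[Proof of Theorem~\ref{thm:cascade}\ref{c:exp}]
Since $D\eqd AM$ with $A$ and $M$ independent, $D$ has a density $f_D$. The function $\omega(x)=x^{1+\kappa}f_D(x)$ is given by
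\[
\omega(e^u)=\int e^{\kappa(u-y)}\alpha(u-y)\,\chi(dy),\qquad\chi(dy)=e^{\kappa y}\,\P(\log M\in dy).
\]
By \eqref{eq:tail}, $x^\kappa\P(M>x)\to2c_D$. So $\chi$ is uniformly bounded on unit intervals, and $\chi(u+\cdot)$ converges vaguely to $2\kappa c_D$ times Lebesgue measure as $u\to\infty$. By the assumption on $\alpha$, $\omega$ is bounded and $\omega(x)\to2\kappa c_D\E A^\kappa=\kappa c_D$ as $x\to\infty$.

Next, $\E D^{1-\kappa}<\infty$. This is trivial if $\kappa=1$. Otherwise we use a standard iteration. Choose $s>\kappa-1$ with $\E A^{-s}<\infty$, then $\epsilon<1$ with $\epsilon\E A^{-s}\le1/2$, then $z_0$ with $\phi(z_0)\le\epsilon$, where $\phi=1-\psi$. We have
\[
\phi(z)=\E\phi(Az)^2\le\epsilon\,\E\phi(Az)+\P(Az\le z_0)\le\epsilon\,\E\phi(Az)+Cz^{-s}.
\]
Iterating gives $\phi(z)\le2Cz^{-s}$, so $D$ has negative moments of all orders less than $s$.

For $i\ge1$, $j\ge2$ and $F\ge0$, the substitution $t=zD$ gives
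\begin{align*}
p_j(z)&=z^\kappa\,\frac{\Gamma(j-\kappa)}{j!}\,\E\,\omega(\Gamma_{j-\kappa}/z),\\
\int_0^\infty z^{\kappa-2}p_i(z)F(z)\,dz&=\frac{\Gamma(i+\kappa-1)}{i!}\,\E\big[D^{1-\kappa}F(\Gamma_{i+\kappa-1}/D)\big].
\end{align*}
Combining the two,
\begin{equation}\label{eq:key}
I(i,j)=\frac{\Gamma(i+\kappa-1)\,\Gamma(j-\kappa)}{i!\,j!}\ \E\Big[D^{1-\kappa}\,\omega\Big(D\,\frac{\Gamma_{j-\kappa}}{\Gamma_{i+\kappa-1}}\Big)\Big].
\end{equation}
The expectation is bounded above. For $j\ge\max(i,2)$, the ratio of gamma variables exceeds some fixed positive constant with probability at least $1/2$. As $D$ is unbounded, the expectation is then also bounded below. Using symmetry and $0<I(1,1)<\infty$, we get for all $i,j$
\[
\rho(i,j)\asymp(ij)^{\kappa-2}(i+j)^{1-2\kappa}.
\]
Normalizing over $i+j=m$ gives $q_m\asymp q_m^{(\kappa-2)}$. For $\kappa=1$ the display reads $\rho\asymp\rho^*$.

Finally let $\kappa=1$ and $j/i\to\infty$. The ratio of gamma variables tends to infinity in probability, so \eqref{eq:key} gives $ij(j-1)I(i,j)\to c_D$. By Lemma~\ref{lem:I}, $c_D/I=\sigma^{-2}$.
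\end{proof}

\subsection{The exactly solvable family}
Here the solution of \eqref{eq:fix} is explicit, and $I(i,j)$ is a beta integral.

\begin{proof}[Proof of Theorem~\ref{thm:cascade}\ref{c:exact}]
Put $\kappa=\beta+2\ge1$. For $s>-\kappa-\frac12$,
\[
\E A^{-s}=4^s\,\frac{\Gamma(\kappa+\frac12+s)\,\Gamma(2\kappa)}{\Gamma(\kappa+\frac12)\,\Gamma(2\kappa+s)}.
\]
This gives $\Phi(1)=1$ and, by the duplication formula, $\Phi(\kappa)=1$. For $\kappa>1$, strict convexity gives $\Phi'(1)<0<\Phi'(\kappa)$. Letting $\kappa\downarrow1$ shows that $\Phi'(1)=0$ when $\kappa=1$. In that case
\[
\sigma^2=(\log\Phi)''(1)=(\log\Gamma)''(\tfrac12)-(\log\Gamma)''(1)=\frac{\pi^2}2-\frac{\pi^2}6=\frac{\pi^2}3.
\]

We claim that $D=1/\Gamma_\kappa$ solves \eqref{eq:fix}. Indeed $1/(D_1+D_2)\eqd\Gamma_{2\kappa}b(1-b)$, where $b\sim\mathrm{Beta}(\kappa,\kappa)$ is independent of $\Gamma_{2\kappa}$. So for $s\ge0$, again by duplication,
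\[
\E\big(A(D_1+D_2)\big)^{-s}=\E A^{-s}\,\frac{\Gamma(2\kappa+s)\,\Gamma(\kappa+s)^2}{\Gamma(\kappa)^2\,\Gamma(2\kappa+2s)}=\frac{\Gamma(\kappa+s)}{\Gamma(\kappa)}=\E D^{-s}.
\]
The ratio $I(i,j)/I$ does not depend on the scale of $D$. We may therefore compute it with $f_D(x)\propto x^{-1-\kappa}e^{-1/x}$, for which
\[
\int_0^\infty f_D(x/z)f_D(y/z)\frac{dz}{z^4}\propto(xy)^{\kappa-2}(x+y)^{1-2\kappa}.
\]
Multiply by $e^{-x-y}x^iy^j/(i!\,j!)$ and integrate in the variables $x+y$ and $x/(x+y)$. With $m=i+j$, the result is
\[
I(i,j)\propto\frac{\Gamma(i+\beta+1)\,\Gamma(j+\beta+1)}{i!\,j!}\cdot\frac{\Gamma(m-1)}{\Gamma(m+2\beta+2)},
\]
with a constant depending only on $\beta$. Hence $q_m=q_m^{(\beta)}$. For $\beta=-1$ the right side is $1/(ij(m-1))$. Its sum over $i,j\ge1$ is $\sum_{m\ge2}2h_{m-1}/(m(m-1))=\pi^2/3$, so $\rho=\rho^*$.
\end{proof}

\section{Selection produces the critical cascade}\label{sec:sel}

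Each model determines a critical weight $A$.

In the Brownian model take $A_v=e^{\sqrt2\,b_v-2t_v}$, where $t_v$ is the lifetime of species $v$ and $b_v$ is the change in its trait over that lifetime. Then $\Phi(s)=2/(2-(s-1)^2)$, so $A$ is critical and $\sigma=1$. Moreover $e^u\alpha(u)\propto e^{-\sqrt2|u|}$.

In the discrete model let $b_v$ be the step of $v$ and put $\Lambda(\theta)=\log(2\E e^{\theta b})$. The quantity $\theta\Lambda'(\theta)-\Lambda(\theta)+\log2$ is the relative entropy of the $\theta$-tilted step law. As the step law has no atoms, this increases continuously from $0$ to $\infty$. So there is $\theta_*>0$ with $\theta_*\Lambda'(\theta_*)=\Lambda(\theta_*)$, and $A_v=e^{\theta_*b_v-\Lambda(\theta_*)}$ is critical. The function $e^u\alpha(u)$ is continuous and $O(e^{-|u|})$.

For the step law of Theorem~\ref{thm:exact} we have $e^{-b}\sim\mathrm{Beta}(\frac32,\frac12)$. We take $A_v=e^{b_v}/4$, the critical weight of Theorem~\ref{thm:cascade}\ref{c:exact}.

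In both discrete cases, the fittest species of a generation are those with the lowest $V_v$. We therefore need to count the vertices below a given level. For a critical cascade put
\[
Z_T(v,x)=\#\{u\succeq v:|u|=T,\ V_u\le x\},\qquad z_T(x)=c_*xe^xT^{-3/2}.
\]

\begin{prop}\label{prop:level}
If $\log^3T\ll x_T\ll\sqrt T$, then $Z_T(v,x_T)/z_T(x_T)\to\mu(v)$ in probability for every $v$.
\end{prop}

The proof rests on the following estimate, proved in appendix~\ref{app}.

\begin{lem}\label{lem:mom}
Let $\log^3t\ll x\ll\sqrt t$, and let $Y=\#\{|u|=t:V_u\le x,\ \min_{l\le t}V_{u_l}\ge0\}/z_t(x)$. For each fixed $y\ge0$, as $t\to\infty$,
\[
\E_yY\to R(y)e^{-y},\qquad\limsup\E_y[Y(Y\wedge1)]\le Ce^{-y},
\]
where $C$ does not depend on $y$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:level}]
Fix $k\ge|v|$ and condition on $\F_k$, on the event that $V_u\ge0$ for all $|u|=k$. For $u\succeq v$ in generation $k$, let $Y_u$ be the variable of Lemma~\ref{lem:mom} for the subtree of $u$, with $t=T-k$ and $x=x_T$. By Doob's inequality for $W$, some later vertex has a negative position with conditional probability at most $W_k$. Otherwise $Z_T(v,x_T)=z_{T-k}(x_T)\sum_uY_u$, and $z_{T-k}(x_T)\sim z_T(x_T)$.

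Both $(Y\wedge1)^2$ and $Y-Y\wedge1$ are at most $Y(Y\wedge1)$. So \eqref{eq:cheb} and Lemma~\ref{lem:mom} give, for $\delta>0$,
\[
\limsup_{T\to\infty}\P\Big(\Big|\sum_uY_u-\sum_uR(V_u)e^{-V_u}\Big|>2\delta+CW_k\ \Big|\ \F_k\Big)\le C(1+\delta^{-2})W_k.
\]
Now let $k\to\infty$, and use $W_k\to0$ and \eqref{eq:deriv}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:exact}, except part~\ref{m:depth}]
Let $\T_n$ be the cascade tree for the weight $A$ above. We claim that for every $v$, the fraction of survivors descending from $v$ tends to $\mu(v)/M$ in probability.

In the discrete model define $x_T$ by $z_T(x_T)=K_T$. Then $x_T=\log K_T+O(\log T)$, and Proposition~\ref{prop:level} gives
\begin{equation}\label{eq:level}
Z_T(v,x_T+s)/K_T\to e^s\mu(v)\qquad\text{for every fixed }s.
\end{equation}
The left side is monotone in $s$, so the convergence is locally uniform in probability. Taking $v=\varnothing$ shows that the last survivor is at position $x_T-\log M+o(1)$ in probability. The claim follows.

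For the Brownian model put
\[
m_T=\sqrt2\,T-\tfrac3{2\sqrt2}\log T,\qquad\hat z_T(x)=\pi^{-1/2}x\,e^{xm_T/T-x^2/(2T)}.
\]
Flath~\cite[Theorem 1.1]{Fla} proves that if $1\ll x_T\ll T$, then the number of species with trait at least $m_T-x_T$, divided by $\hat z_T(x_T)$, converges in probability to the limit of the derivative martingale. Choose such an $x_T$ with $\hat z_T(x_T)=K_T$. Suppose $v$ is born at time $t$ with trait $y$, and apply the theorem to its descendants. The number of them above $m_T-x_T-s/\sqrt2$, divided by $K_T$, tends to $e^se^{\sqrt2y-2t}D_v$, where $D_v>0$ is the derivative martingale limit of the process founded by $v$. These variables satisfy $D_v=A_v(D_{v1}+D_{v2})$ and have the independence required in section~\ref{sub:cascade}. So the analogue of \eqref{eq:level} holds up to a random factor common to all $v$, and the claim follows as before.

By the claim, the generation $k$ ancestors of the $n$ sampled species converge in law to those of $n$ samples from $\mu/M$. Since $\mu$ has no atoms, the latter are distinct with probability tending to $1$ as $k\to\infty$. When distinct, they determine the tree. This proves~\ref{m:conv}.

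Part~\ref{m:rho} is Theorem~\ref{thm:cascade}\ref{c:lln}--\ref{c:exp}. In the setting of Theorem~\ref{thm:exact} we use Theorem~\ref{thm:cascade}\ref{c:exact} instead, which gives $\rho=\rho^*$ and $\sigma^2=\pi^2/3$.

For~\ref{m:tv}, the first statement follows from $\rho\asymp\rho^*$. Let $i$ have law $q_m^*$ and let $j=m-i$. Then $\max(i,j)/\min(i,j)\to\infty$ in probability. By~\ref{m:rho} and symmetry, the bounded variable $\rho(i,j)/\rho^*(i,j)$ tends to $\pi^2/(3\sigma^2)$ in $L^1$. Its mean is $a(m)/a^*(m)$, which gives the asymptotics of $a(m)$. Divided by its mean it equals $q_m(i)/q_m^*(i)$, which therefore tends to $1$ in $L^1(q_m^*)$.
\end{proof}

\section{Limit law for the depth of a leaf}\label{sec:depth}

Along a sampled ray, the positions behave like a random walk conditioned to stay positive. A side branch is visible roughly when this walk is below $\log n$, so the depth is an occupation time.

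For $y\ge0$, let $\P^\uparrow_y$ be the law under which $(S_l)_{l\le k}$ has density $R(S_k)\1_{\underline S_k\ge0}/R(y)$ with respect to $\P_y$, for each $k$. Attach to the walk independent i.i.d.\ marks $\eta_k$ with $\P(\eta_k\le z)=\psi(z)$, and put
\[
H(\lambda)=\#\{k\ge0:\eta_ke^{S_k}\le\lambda\}.
\]

\begin{lem}\label{lem:occ}
Under each $\P_y^\uparrow$, $\sigma^2H(\lambda)/\log^2\lambda\to\tau$ in law as $\lambda\to\infty$. Also $\sup_y\E^\uparrow_yH(\lambda)^2\le C\log^4\lambda$ for $\lambda\ge2$.
\end{lem}

\begin{proof}
Let $L=\log\lambda$. By \eqref{eq:G1}, the expected number of visits to $[l,l+1]$ under $\P^\uparrow_y$ is at most $C(1+l)$, uniformly in $y$. Hence
\[
\sup_y\E_y^\uparrow H(\lambda)\le C\sum_{l\ge0}(1+l)\psi(e^{L-l})\le CL^2.
\]
The second moment bound follows by expanding the square and using the Markov property. Let $J=\#\{k:S_k\le L\}$. Since $\psi(z)\le Cz^{3/4}$ and $\psi(\infty)=1$,
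\[
\E_y^\uparrow|H(\lambda)-J|\le C\sum_{l\ge0}(1+l)\sup_{x\in[l,l+1]}\big|\psi(e^{L-x})-\1_{x\le L}\big|=o(L^2).
\]
Under $\P^\uparrow_y$, the process $S_{\lfloor tL^2/\sigma^2\rfloor}/L$ converges to a three-dimensional Bessel process started at $0$~\cite{CC}. By \eqref{eq:L1}, $\P_y^\uparrow(S_k\le L)\le CL^3k^{-3/2}$, so times $k>KL^2$ contribute at most $CL^2/\sqrt K$ to $\E^\uparrow_yJ$. Therefore $\sigma^2J/L^2$ converges in law to the total time that the Bessel process spends in $[0,1]$. This has the law of $\tau$~\cite{CT}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\ref{m:depth}]
The argument applies to every critical cascade, so it also completes Theorem~\ref{thm:exact}. Couple the Poisson samples so that they increase with $\lambda$, and let $\xi,\xi'$ be two further independent rays with law $\mu/M$. Let $\eta_l(\xi)e^{V_{\xi_l}}$ be the least $\lambda$ at which the sample contains a descendant of the sibling of $\xi_{l+1}$. Let $H_\xi(\lambda)$ be the number of $l$ for which this value is at most $\lambda$.

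Fix $k$ and $\delta>0$, and let $E$ be the event that $M\ge\delta$ and $V_u\ge0$ for all $|u|\ge k$. On $E$, for $|u|\ge k$, the mass $\mu(u)$ is the limit of the nonnegative martingale
\[
\sum_{w\succeq u,\ |w|=t}R(V_w)e^{-V_w}\1\{V\ge0\text{ on the path from }u\text{ to }w\}.
\]
By Fatou's lemma this limit has conditional mean at most $R(V_u)e^{-V_u}$. Along a fixed path to $u$, the marks $\eta_l$ of the side branches are i.i.d.\ with distribution function $\psi$. They are independent of the positions on the path and of the subtree of $u$. Summing over paths with \eqref{eq:m21}, we find the following for $|v|=k$. Given $\F_k$, the law of $(V_{\xi_{k+l}},\eta_{k+l}(\xi))_{l\ge0}$ restricted to $E\cap\{\xi_k=v\}$ is at most
\begin{equation}\label{eq:dom}
\delta^{-1}R(V_v)e^{-V_v}\,\P^\uparrow_{V_v}.
\end{equation}
This holds first on cylinder sets, and then on all sets by a monotone class argument. In the same way, for $v\ne v'$, the joint law for the two rays restricted to $E\cap\{\xi_k=v,\ \xi'_k=v'\}$ has a bounded density with respect to $\P^\uparrow_{V_v}\otimes\P^\uparrow_{V_{v'}}$.

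Such a density can be approximated in $L^1$ by functions of finitely many coordinates, and those coordinates change $H$ by a bounded amount. So by the Markov property, the limit in Lemma~\ref{lem:occ} is unaffected by the density. The probability of $E\cap\{\xi_k\neq\xi_k'\}$ tends to $1$ as $k\to\infty$ and $\delta\to0$. We conclude that $\sigma^2(H_\xi(\lambda),H_{\xi'}(\lambda))/\log^2\lambda$ converges in law to two independent copies of $\tau$.

The tree spanned by $\xi$, $\xi'$ and the first $n-2$ sample points is a copy of $\T_n$. With probability tending to $1$, the depth $d_n$ of $\xi$ in it satisfies
\[
H_\xi(n/\log n)\le d_n\le H_\xi(n\log n)+1,
\]
and likewise for $\xi'$. So the depths of two leaves, multiplied by $\sigma^2/\log^2n$, converge to independent copies of $\tau$. By exchangeability, the empirical law of all $n$ rescaled depths converges in probability to the law of $\tau$.

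On $E$ the upper bound on $d_n$ fails with probability $O(e^{-n})$, and always $d_n\le n$. So \eqref{eq:dom} and Lemma~\ref{lem:occ} give $\E[d_n^2\1_E]=O(\log^4n)$. The second moments of the empirical laws are therefore tight, and their means converge in probability to $\E\tau=1$.
\end{proof}

\section{Split frequencies under ongoing extinction}\label{sec:queen}

We show that the split frequencies are those of the cascade with $A=e^{\theta b-(1+\theta^2/2)t}$, where $t$ is the lifetime of an unkilled species and $b$ is the change in its trait. With $\kappa=2/\theta^2=1/(1-r)$,
\begin{equation}\label{eq:Phi}
\Phi(s)=\frac2{2-(s-1)(s-\kappa)/\kappa}
\end{equation}
wherever the denominator is positive. This cascade is subcritical, and $I=r/2$ by \eqref{eq:Isub}. Let $\rho$ be its split frequencies.

Let $X_u(t)$ be the distance of a living species $u$ above the threshold. In this section $\P_x$ means that the initial distance is $x$, and $\F_t$ is the history up to time $t$. Put
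\[
w_u(t)=X_u(t)e^{\theta X_u(t)-rt},\qquad M_t=\sum_{u\text{ alive at }t}w_u(t).
\]
Under $\mathbf Q_x$ let $X$ be a three-dimensional Bessel process started at $x$, and let $w(t)=X_te^{\theta X_t-rt}$. The many-to-one formula and Girsanov's theorem give
\begin{equation}\label{eq:bes}
\E_x\sum_uw_u(t)F(X_u(t))=M_0\,\mathbf Q_x[F(X_t)].
\end{equation}
In particular $M_t$ is a martingale. Let $\nu(u)$ be the limit of the part of $M_T$ due to descendants of $u$. This defines a measure $\nu$ on rays with total mass $M=\lim M_T$.

Louidor and Saglietti~\cite[Proposition 1.1 and Theorem 1.2]{LoS} prove that $\E_xM=M_0$, that $M>0$ almost surely on survival, and that the population size divided by $cT^{-3/2}e^{rT}$ tends to $M$ almost surely, where $c=c(\theta)$. Applied to each subtree, this shows that the fraction of living species descending from $u$ tends to $\nu(u)/M$.

\begin{lem}\label{lem:far}
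For some $p\in(1,2)$ we have $\sup_{x\ge1}\E_x(M/M_0)^p<\infty$, and $\E_x\sum_uw_u(t)^p\to0$ as $t\to\infty$ for each $x>0$. As $x\to\infty$, $M/M_0$ converges in law to $2D$.
\end{lem}

\begin{proof}
We can take $X_t\le x+|\mathbf B_t|$ with $\mathbf B$ a three-dimensional Brownian motion. Then $w(t)\le(1+x)e^{\theta x}e^{(1+\theta)|\mathbf B_t|-rt}$. For $p$ close to $1$, \eqref{eq:bes} gives some $\delta>0$ with
\[
\E_x\sum_uw_u(t)^p\le CM_0\big((1+x)e^{\theta x}\big)^{p-1}e^{-\delta t}.
\]
Given $\F_k$, the increment $M_{k+1}-M_k$ is a sum of independent centered terms. Ignoring killing, the number of descendants of a species after unit time has all moments and is independent of the motions. So the von Bahr--Esseen and H\"older inequalities give
\[
\E_x|M_{k+1}-M_k|^p\le C\,\E_x\sum_uw_u(k+1)^p.
\]
Thus $M_k/M_0\to M/M_0$ in $L^p$, uniformly in $x\ge1$. For fixed $k$, as $x\to\infty$, $M_k/M_0$ converges in law to $\sum_ue^{\theta y_u(k)-(1+\theta^2/2)k}$, where $y_u(k)$ are the traits in the unkilled model. As $k\to\infty$ this martingale converges in $L^p$ to a solution of \eqref{eq:fix} with mean $1$. Since $\E D=1/2$, that solution is $2D$.
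\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:queen}]
We apply Lemma~\ref{lem:lln} to $\nu$, with $\cC_k$ the species alive at time $k$. By Lemma~\ref{lem:far},
\[
\varepsilon_k\le\sum_uw_u(k)\1_{X_u(k)<1}+C\sum_uw_u(k)^p.
\]
The first sum has mean $M_0\mathbf Q_x(X_k<1)\to0$, and the mean of the second tends to $0$ too. So \ref{h:a} holds and $\nu$ has no atoms. As in section~\ref{sec:sel}, the genealogy of the sample converges to the tree spanned by $n$ samples from $\nu/M$.

For \ref{h:b} it suffices to show that $\E_x\cN_\lambda(B)/(\lambda M_0)\to\rho(B)$ for every $x>0$. Let $P_B(y,z)$ be defined like $P_B(z)$, with $D$ replaced by the variable $M/M_0$ under $\P_y$. Then $P_B(y,z)\le\min(1,z^2)$. By Lemma~\ref{lem:far}, $P_B(y,z')\to P_B(2z)$ as $y\to\infty$ and $z'\to z$. Species split at rate $1$, so \eqref{eq:bes} gives
\[
\frac{\E_x\cN_\lambda(B)}{\lambda M_0}=\mathbf Q_x\Big[\int_0^\infty\frac{P_B(X_t,\lambda w(t))}{\lambda w(t)}\,dt\Big].
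\]
Fix $K>0$ and let $\zeta$ be the first time at which $\lambda w(t)=K$. Since $w(t)\to0$, this is finite for large $\lambda$. As $\lambda\to\infty$ we have $\zeta\to\infty$, and so $X_\zeta\to\infty$. By the strong Markov property, $\log(\lambda w(\zeta+\cdot))$ converges in law to a Brownian motion with drift $-r$ started at $\log K$. The expected occupation density of this limit is $1/r$ below its starting point. Fatou's lemma, followed by $K\to\infty$, gives
\[
\liminf_{\lambda\to\infty}\frac{\E_x\cN_\lambda(B)}{\lambda M_0}\ge\frac1r\int_0^\infty P_B(2z)\frac{dz}{z^2}=\frac{2I(B)}r=\rho(B).
\]
The same holds for $B^c$, while $\E_x\cN_\lambda(B)+\E_x\cN_\lambda(B^c)\le\lambda M_0$. So the limit is $\rho(B)$, and Lemma~\ref{lem:lln} shows that the split frequencies are $\rho$.

At $s=1-\kappa$ the denominator in \eqref{eq:Phi} is $3-2\kappa$, which is positive exactly when $r<1/3$. The density of $\log A$ is a continuous two-sided exponential, and $\Phi$ is finite near $\kappa$. So Theorem~\ref{thm:cascade}\ref{c:exp} applies and gives $\beta=\kappa-2=-1+r/(1-r)$.
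\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ADH} E. A\"id\'ekon, W. Da Silva and X. Hu. The scaling limit of the volume of loop $O(n)$ quadrangulations. Preprint, 2024.
\bibitem{AS} E. A\"id\'ekon and Z. Shi. The Seneta--Heyde scaling for the branching random walk. \emph{Ann. Probab.} 42 (2014).
\bibitem{Ald96} D. Aldous. Probability distributions on cladograms. In \emph{Random Discrete Structures}, IMA Vol. Math. Appl. 76, Springer, 1996.
\bibitem{Ald01} D. Aldous. Stochastic models and descriptive statistics for phylogenetic trees, from Yule to today. \emph{Statist. Sci.} 16 (2001).
\bibitem{AJ2} D. Aldous and S. Janson. The critical beta-splitting random tree II: Overview and open problems. arXiv:2303.02529.
\bibitem{AJL} D. Aldous, S. Janson and X. Li. The harmonic descent chain. \emph{Electron. Commun. Probab.} 29 (2024).
\bibitem{AP} D. Aldous and B. Pittel. The critical beta-splitting random tree I: Heights and related results. \emph{Ann. Appl. Probab.} 35 (2025).
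\bibitem{BBS} J. Berestycki, N. Berestycki and J. Schweinsberg. The genealogy of branching Brownian motion with absorption. \emph{Ann. Probab.} 41 (2013).
\bibitem{BK} J. D. Biggins and A. E. Kyprianou. Measure change in multitype branching. \emph{Adv. Appl. Probab.} 36 (2004).
\bibitem{BF} M. Blum and O. Fran\c cois. Which random processes describe the tree of life? \emph{Syst. Biol.} 55 (2006).
\bibitem{BCM} A. Brandenberger, B. Chin and E. Mossel. Asymptotics for the harmonic descent chain and applications to critical beta-splitting trees. Preprint, 2025.
\bibitem{BDMM} \'E. Brunet, B. Derrida, A. H. Mueller and S. Munier. Effect of selection on ancestry: an exactly soluble case and its phenomenological generalization. \emph{Phys. Rev. E} 76 (2007).
\bibitem{Bur} D. Buraczewski. On tails of fixed points of the smoothing transform in the boundary case. \emph{Stochastic Process. Appl.} 119 (2009).
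\bibitem{CC} F. Caravenna and L. Chaumont. Invariance principles for random walks conditioned to stay positive. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 44 (2008).
\bibitem{CCM} L. Chen, N. Curien and P. Maillard. The perimeter cascade in critical Boltzmann quadrangulations decorated by an $O(n)$ loop model. \emph{Ann. Inst. H. Poincar\'e D} 7 (2020).
\bibitem{CMS} Y. Chorbadzhiyska, M. Minchev and M. Savov. Asymptotics for beta-splitting trees via homogeneous fragmentations and meromorphic potential theory. arXiv:2608.18320.
\bibitem{CT} Z. Ciesielski and S. J. Taylor. First passage times and sojourn times for Brownian motion in space and the exact Hausdorff measure of the sample path. \emph{Trans. Amer. Math. Soc.} 103 (1962).
\bibitem{DS} B. Derrida and H. Spohn. Polymers on disordered trees, spin glasses, and traveling waves. \emph{J. Stat. Phys.} 51 (1988).
\bibitem{Don} R. A. Doney. Local behaviour of first passage probabilities. \emph{Probab. Theory Related Fields} 152 (2012).
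\bibitem{DL} R. Durrett and T. Liggett. Fixed points of the smoothing transformation. \emph{Z. Wahrsch. Verw. Gebiete} 64 (1983).
\bibitem{Fel} W. Feller. \emph{An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed. Wiley, 1971.
\bibitem{Fla} G. Flath. The number of particles at sublinear distances from the tip in branching Brownian motion. arXiv:2504.20833.
\bibitem{FB} Y. Fyodorov and J.-P. Bouchaud. Freezing and extreme-value statistics in a random energy model with logarithmically correlated potential. \emph{J. Phys. A} 41 (2008).
\bibitem{HHSS} O. Hagen, K. Hartmann, M. Steel and T. Stadler. Age-dependent speciation can explain the shape of empirical phylogenies. \emph{Syst. Biol.} 64 (2015).
\bibitem{Hea} S. B. Heard. Patterns in phylogenetic tree balance with variable and evolving speciation rates. \emph{Evolution} 50 (1996).
\bibitem{Jan} S. Janson. Fringe trees of Patricia tries, compressed binary search trees, and three other random full binary trees. arXiv:2405.01239.
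\bibitem{KP} J.-P. Kahane and J. Peyri\`ere. Sur certaines martingales de Benoit Mandelbrot. \emph{Adv. Math.} 22 (1976).
\bibitem{KS} S. Keller-Schmidt, M. Tu\u grul, V. Egu\'iluz, E. Hern\'andez-Garc\'ia and K. Klemm. Anomalous scaling in an age-dependent branching model. \emph{Phys. Rev. E} 91 (2015).
\bibitem{LS} A. Lambert and T. Stadler. Birth--death models and coalescent point processes: the shape and probability of reconstructed phylogenies. \emph{Theor. Popul. Biol.} 90 (2013).
\bibitem{Liu} Q. Liu. On generalized multiplicative cascades. \emph{Stochastic Process. Appl.} 86 (2000).
\bibitem{LoS} O. Louidor and S. Saglietti. A strong law of large numbers for super-critical branching Brownian motion with absorption. \emph{J. Stat. Phys.} 181 (2020); arXiv:1708.08440.
\bibitem{Ma} H. Ma. The height of discrete-time critical beta-splitting trees. arXiv:2609.14329.
\bibitem{MR} H. Ma and Y.-X. Ren. Double jump in the maximum of two-type reducible branching Brownian motion. Preprint.
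\bibitem{Mal} B. Mallein. Genealogy of the extremal process of the branching random walk. \emph{ALEA} 15 (2018).
\bibitem{Ner} O. Nerman. On the convergence of supercritical general (C-M-J) branching processes. \emph{Z. Wahrsch. Verw. Gebiete} 57 (1981).
\bibitem{Shi} Z. Shi. \emph{Branching Random Walks}. Lecture Notes in Math. 2151, Springer, 2015.
\bibitem{Svi} S. P. Svihla. Exact asymptotics for the harmonic descent chain and extended convergence bounds for recursive statistics. arXiv:2611.00347.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:mom}}\label{app}

Put $Q_t(y,x)=\E_y[e^{S_t-x};S_t\le x,\ \underline S_t\ge0]$. By \eqref{eq:m21}, a vertex in generation $s$ at position $w$, whose path has stayed nonnegative, contributes on average
\[
F_s(w)=\frac{e^{x-w}Q_{t-s}(w,x)}{z_t(x)}=\frac{t^{3/2}}{c_*x}\,e^{-w}Q_{t-s}(w,x)
\]
to $Y$. Apply \eqref{eq:L2} on short intervals within a bounded distance of $x$, and \eqref{eq:L1} elsewhere. This gives $Q_t(y,x)\sim c_*R(y)xt^{-3/2}$, so $\E_yY=F_0(y)\to R(y)e^{-y}$.

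For the second claim, expand the first factor of $Y(Y\wedge1)$ as a sum over the counted vertices $u$. Group the other counted vertices by their last common ancestor $u_s$ with $u$. Given the path to $u$, group $s$ contributes at most $F_s(V_{u_s})$ to $Y$ on average. The function $a\mapsto a\wedge1$ is concave and subadditive. Summing over $u$ with $u_s$ fixed and using \eqref{eq:m21}, we get
\[
\E_y[Y(Y\wedge1)]\le\frac{\E_yY}{z_t(x)}+e^{-y}\sum_{s<t}\E_y\big[e^{S_s}F_s(S_s)\,(F_s(S_s)\wedge1);\ \underline S_s\ge0\big].
\]
The first term tends to $0$.

For $s\le t/2$, \eqref{eq:L1} gives $F_s(w)\le C(1+w)e^{-w}$. By \eqref{eq:G1}, these terms contribute at most
\[
Ce^{-y}\int(1+w)^2e^{-w}\,G_y(dw)\le Ce^{-y}.
\]

Now let $s>t/2$ and $w\in[l,l+1]$, where $l\ge0$ is an integer. Shifting the path up by $l+1-w$ shows that $Q_{t-s}(w,x)\le e\,Q_{t-s}(l+1,x+1)$. From \eqref{eq:G1}, \eqref{eq:L1} and $Q\le1$ respectively,
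\begin{gather*}
\sum_{j\ge0}Q_j(l+1,x+1)\le C(1+l),\\
\P_y(S_s\in[l,l+1],\ \underline S_s\ge0)\le C(1+y)(1+l)t^{-3/2},\qquad F_s(w)\le Ct^{3/2}e^{-l}.
\end{gather*}
So the terms with $s>t/2$ contribute at most
\[
\frac{C(1+y)e^{-y}}x\sum_{l\ge0}(1+l)^2\min(1,t^{3/2}e^{-l})\le\frac{C\log^3t}x,
\]
which tends to $0$. \qed

\end{document}
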